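\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{a4}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\hat{\mathbb Z}_p}
\newcommand{\Zl}{\hat{\mathbb Z}_\ell}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathscr B}
\newcommand{\OO}{\mathscr O}
\newcommand{\AR}{\ensuremath{\mathsf{AR}}}
\newcommand{\ANR}{\ensuremath{\mathsf{ANR}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
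\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Fixed points on balls]{Fixed points of continuous finite group actions on finite-dimensional compact convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Which finite groups $G$ have a fixed point whenever they act by homeomorphisms on a closed Euclidean ball? Oliver answered the corresponding question for smooth and simplicial actions in 1975. We answer it for arbitrary actions, and the answer is different. We prove (1) if $G$ is hyperelementary, or is an extension of a $p$-group by an $\F_p$-elementary group, then every action of $G$ on a finite-dimensional compact \AR\ has a fixed point, and (2) every other finite group acts on a ball without fixed points, by an action that is piecewise linear off finitely many boundary points. Corollaries are (a) commuting homeomorphisms of a ball whose orders divide $p^aq^b$ have a common fixed point, and (b) for $n$ prime to $6$, the group $S_4\times\Z_n$ acts on a ball without fixed points if and only if $2$ has even order modulo $n$, although it never does so smoothly. Finally, we (3) extend the classification to compact Lie groups.
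\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A \emph{ball} is a space homeomorphic to the closed unit ball of some $\R^m$, or equivalently to a nonempty finite-dimensional compact convex set. Actions are continuous, and nothing more is assumed of them unless we say so. A \emph{fixed point} of an action of $G$ on $X$ is a point fixed by all of $G$, and $X^G$ is the set of these points.

By Brouwer's Theorem, a cyclic group acting on a ball has a fixed point. Whether other finite or compact groups must have one is among the oldest questions on transformation groups (see \cite{Eilenberg,Smith60}). Smith \cite{Smith41} showed that $p$-groups must. Floyd and Richardson \cite{FR} found an action of $A_5$ without fixed points. Oliver \cite{Oliver75} then proved that a finite group $G$ has a fixed point in every \emph{smooth} action on a ball, or equivalently in every \emph{simplicial} one, if and only if there is a series
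\begin{equation}\label{oliver}
P\trianglelefteq H\trianglelefteq G,\qquad P\text{ a $p$-group},\quad H/P\text{ cyclic},\quad G/H\text{ a $q$-group},
\end{equation}
for some primes $p$ and $q$, not necessarily distinct.

The fixed point in Oliver's Theorem comes from the chain of implications
$$
X^P\text{ is acyclic mod }p\ \Longrightarrow\ \chi(X^H)=1\ \Longrightarrow\ \chi(X^G)\equiv1\pmod q .
$$
For an arbitrary action $X^H$ may have infinitely generated cohomology, and the middle statement has no meaning. Smith theory and the Lefschetz Theorem still give a fixed point when $G=H$. Mundet i Riera \cite{Mundet} has shown that some subgroup, of index bounded in terms of the dimension, always has one. As far as we know, however, the classification has remained open for continuous actions, and even the case of $\Z_6\times\Z_6$ has not been decided. The analogous property for convex compacta of all dimensions is the subject of recent work of Monod, Tamuz, and Teryoshin \cite{MTT}.

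Two examples show what to expect. The groups $S_4\times\Z_5$ and $S_4\times\Z_7$ both have a series \eqref{oliver}, with $P$ the Klein four-group and $H$ of index $2$. It turns out that every action of the second group on a ball has a fixed point, whereas the first acts on a ball without one. The reason is that $2$ has odd order modulo $7$ and even order modulo $5$.

\begin{definition}\label{class}
A finite group is \emph{hyperelementary} if it is a semidirect product $C\rtimes T$, where $T$ is a $q$-group for some prime $q$ and $C$ is cyclic of order prime to $q$. It is \emph{$\F_p$-elementary} if the decomposition can be chosen so that $p$ does not divide $|C|$ and each element of $T$ acts on $C$ as $x\mapsto x^{p^i}$ for some $i\ge0$. We allow $q=p$.

Let $O_p(G)$ be the largest normal $p$-subgroup of $G$. The class $\B$ consists of the finite groups $G$ such that either $G$ is hyperelementary, or $G/O_p(G)$ is $\F_p$-elementary for some prime $p$.
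\end{definition}

\begin{theorem}\label{main}
For a finite group $G$ the following are equivalent.
\begin{enumerate}
\item Every action of $G$ on a ball has a fixed point.
\item Every action of $G$ on a finite-dimensional compact \AR\ has a fixed point.
\item $G\in\B$.
\end{enumerate}
\end{theorem}

Our first aim is to construct an action without fixed points for each $G\notin\B$. In outline, the construction resembles one of van Mill and West \cite[Theorem 5.1]{vMW}. They produce actions on the Hilbert cube that are not equivariant \ANR's by working only on the complement of a closed set. The complement is recognized by a theorem that ignores the group, and the action extends over the missing set because orbits have been made small near it. They use this to prescribe a fixed point set. We also work on a complement, but to remove one. Our missing set is a finite subset of the boundary of a ball, and the group permutes it. The obstruction to contractibility is pushed into this set one level at a time, each level interacting only with its neighbors, in the spirit of their Venetian Blind Lemma \cite[Lemma 3.5]{vMW}.

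Our second aim is to prove that the groups in $\B$ have fixed points, however wild the action. For this we use the same shift through infinitely many levels, now applied to finer and finer nerves of $X^P$. It takes the place of the Euler characteristic of $X^H$.

Several other ideas are borrowed. The shift is a form of the Eilenberg swindle. Quinn \cite{Quinn} realized finiteness obstructions at ends in order to obtain exotic actions on balls. Equivariant maps of linear spheres with prescribed degree were used by Conner and Floyd \cite{CF}, and Oliver \cite{Oliver77} related smooth actions on balls to isomorphisms of permutation lattices. The algebra of Section~\ref{lattices} belongs to Dress's induction theory \cite{Dress}. Controlled finite dominations of compacta, as in Section~\ref{fixed}, appear in \cite{RY} and \cite{BLR}.

\subsection{Some topology of noncompact manifolds}\label{tools}
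In place of the Chapman Complement Theorem used in \cite{vMW}, we need three finite-dimensional recognition theorems.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} \emph{A contractible PL manifold without boundary, of dimension $m\ge5$, that is simply connected at infinity is homeomorphic to $\R^m$} (Stallings \cite{Stallings}).
\item\label{T2} \emph{If $m\ge4$, a manifold with interior homeomorphic to $\R^m$ and boundary homeomorphic to $\R^{m-1}$ is homeomorphic to a closed half-space} (Cantrell and Doyle; see \cite[Section 9]{CKS}).
\item\label{T3} \emph{A compact contractible topological manifold of dimension at least $6$ with simply connected boundary is a ball.} This follows from the topological Poincar\'e Theorem \cite{Newman} and the Schoenflies Theorem \cite{Brown}.
\end{enumerate}

\subsection{How the paper is organized}
In Section~\ref{construction} we show that a certain isomorphism of $G$-lattices yields an action on a ball without fixed points (Theorem~\ref{action}). In Section~\ref{lattices} we show that such an isomorphism exists whenever $G\notin\B$ (Theorem~\ref{relation}). Together these prove that (1) implies (3) in Theorem~\ref{main}. That (3) implies (2) is contained in Theorem~\ref{fpt}, and (2) trivially implies (1). Section~\ref{applications} treats examples and compact Lie groups.

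\tableofcontents

\section{Preliminaries}\label{prelim}

We write $\Z_n$ for the cyclic group of order $n$, $\Zp$ for the $p$-adic integers, and $\N$ for $\{0,1,2,\dots\}$. The stabilizer of $x$ in $G$ is $G_x$. A \emph{compactum} is a compact metrizable space. Cohomology is \v Cech cohomology, and $H_c^*$ is integral cohomology with compact supports.

Let $k$ be a field. A \emph{$k$-homology \AR} is a nonempty finite-dimensional compactum $Y$ with $\tilde H^*(Y;k)=0$ that is also \emph{locally acyclic}: every closed neighborhood $A$ of a point contains a closed neighborhood $A'$ of that point such that $\tilde H^*(A;k)\to\tilde H^*(A';k)$ is zero. A finite-dimensional compact \AR\ is a $k$-homology \AR\ for every $k$. The following is due to Smith and Floyd; see \cite[Chapters III--V]{Borel}.

\begin{lemma}\label{smith}
If a finite $p$-group $P$ acts on an $\F_p$-homology \AR\ $Y$, then $Y^P$ is an $\F_p$-homology \AR.
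\end{lemma}

\begin{proof}
By induction we may assume that $P=\Z_p$. Smith's Theorem says that $Y^P$ is nonempty and acyclic mod $p$. We recall the argument for the local statement. Let $d=\dim Y$ and $y\in Y^P$. Choose small closed invariant neighborhoods $A_0\supseteq\dots\supseteq A_{d+1}$ of $y$ such that each inclusion is zero on $H^*(-,y;\F_p)$. The spectral sequence for the Borel cohomology $H_P^*(A_i,y;\F_p)$ has only $d+1$ rows, so $A_{d+1}\to A_0$ is zero on Borel cohomology. In high degrees, the latter is naturally isomorphic to the total cohomology of $(A_i^P,y)$.
\end{proof}

A \emph{$G$-lattice} over $\Lambda=\Z$ or $\Zp$ is a $\Lambda G$-module that is finitely generated and free over $\Lambda$. It is \emph{invertible} if it is a direct summand of $\Lambda[S]$ for a finite $G$-set $S$. Induction, restriction, inflation and tensor products preserve invertibility. We call a $G$-lattice \emph{properly induced} if it is a finite direct sum of lattices $\Ind_K^GM$, with $K$ a proper subgroup and $M$ an invertible $K$-lattice. The trivial lattice is denoted by $\Z$.

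Lattices over $\Zp$ satisfy the Krull--Schmidt Theorem, and they are determined by their characters if $p$ does not divide $|G|$. Two lattices over $\Z$ are in the same \emph{genus} if their completions are isomorphic at every prime. We use the following standard results.

\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} \emph{The trivial character of $G$ is an integral combination of the permutation characters of sets $G/K$ with $K$ hyperelementary} (Solomon; see \cite[Chapter 8]{Isaacs}).
\item\label{A2} \emph{$K_0(\Z G)$ is generated by modules induced from projective modules of hyperelementary subgroups} (Swan \cite{Swan}).
\item\label{A3} \emph{$K_0(\Zp G)$ is generated by modules induced from projective modules of those hyperelementary subgroups $C\rtimes T$ in which each element of $T$ acts on the $p'$-part of $C$ as a power of $x\mapsto x^p$} (\cite[Theorem 39]{Serre}, for the field of $p$-adic numbers).
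\item\label{A4} \emph{If $M$ and $M'$ are in the same genus, then $M\oplus\Z G\cong M'\oplus W$ for some finitely generated projective $W$} (Roiter; see \cite[\S31]{CR}).
\item\label{A5} \emph{If $M$ is an indecomposable $G$-lattice over $\Zp$ with vertex $L$, then its restriction to the normalizer $N_G(L)$ has a summand $M'$ such that $\Ind_{N_G(L)}^GM'\cong M\oplus M''$, where the indecomposable summands of $M''$ have vertices of order less than $|L|$} (Green; see \cite[\S20]{CR}).
\end{enumerate}

\section{Actions on balls without fixed points}\label{construction}

\subsection{Existence of the actions}

\begin{theorem}\label{action}
Let $G$ be a finite group. If there are properly induced $G$-lattices $A$ and $B$ with $\Z\oplus A\cong B$, then $G$ acts on a ball without fixed points. The complement of a finite invariant subset of the boundary has a PL structure in which the action is PL.
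\end{theorem}

\begin{proof}
Since $B\ne0$, the group $G$ is nontrivial. We build a noncompact contractible $G$-polyhedron, and then thicken and compactify it.

\begin{step}
The shift.
\end{step}

There is a finite $G$-set $E=E_A\sqcup E_B$ without fixed points such that
$$
A=\bigoplus_{e\in E_A}M_e,\qquad B=\bigoplus_{e\in E_B}M_e,
$$
where $gM_e=M_{ge}$ and $M_e$ is an invertible $G_e$-lattice. Choose a complement for one $e$ in each orbit and translate it. This gives a finite $G$-set $S=\bigsqcup_{e\in E}S_e$ and decompositions $\Z[S_e]=M_e\oplus M'_e$ that are permuted by $G$.

Write the elements of $\Z[S\times\N]$ as finite sums of terms $xt^j$, with $x\in\Z[S]$, and call $j$ the \emph{level}. Fix an isomorphism $\psi:B\to\Z\oplus At^0$, and define
$$
\partial:\Z[S\times\N]\to\Z\oplus\Z[S\times\N],\qquad
\partial(xt^j)=\begin{cases}
xt^j & (x\in M'_e),\\
xt^{j+1} & (x\in A),\\
xt^{j-1} & (x\in B,\ j\ge1),\\
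\psi(x) & (x\in B,\ j=0).
\end{cases}
$$
Give the summand $\Z$ level $0$. By inspection,
\begin{enumerate}
\item $\partial$ is an isomorphism of $G$-modules,
\item $\partial$ and $\partial^{-1}$ change levels by at most $1$, and
\item if $s\in S_e$ and $j\ge1$, then $\partial(st^j)\in\Z[S_e\times\N]$.
\end{enumerate}
By (2), the matrices of $\partial$ and $\partial^{-1}$ have finitely many nonzero entries in each row and column. Hence
\begin{enumerate}[resume]
\item the transpose of $\partial$ is an isomorphism on finitely supported functions.
\end{enumerate}

\begin{step}
A space of spheres.
\end{step}

Let $V$ be the sum of two copies of the complex reduced regular representation of $G$. Let $n\ge4$ be its real dimension and $\Sigma$ its unit sphere. Then $G$ preserves the orientation of $\Sigma$, and $\Sigma^G=\emptyset$. For each proper subgroup $L$, the set $\Sigma^L$ is a sphere of positive dimension, and infinitely many of its points have stabilizer exactly $L$.

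Choose an equivariant map $e\mapsto x_e$ from $E$ to $\Sigma$. For each $e$, attach a ray $\{e\}\times[0,\infty)$ to $\Sigma$ by identifying $(e,0)$ with $x_e$. For each $s\in S_e$ and $j\in\N$, attach a copy $\{(s,j)\}\times\Sigma$ of $\Sigma$ by identifying $(s,j,x_e)$ with $(e,j)$. Call the result $Y$, and let $G$ act on the new spheres by $g(s,j,v)=(gs,j,gv)$. The fundamental classes of the spheres give an identification of $G$-modules
$$
H_{n-1}(Y)=\Z\oplus\Z[S\times\N].
$$
For an interval $I\subseteq[0,\infty)$, let $Y_eI$ be the union of $\{e\}\times I$ and the spheres indexed by $(s,j)$ with $s\in S_e$ and $j\in I$.

\begin{claim}
Let $J$ be a subgroup of $G_e$, and let $Y'$ be $Y$ or $Y_e[j-1,j+1]$, $j\ge1$. Every $J$-invariant class in $H_{n-1}(Y')$ is represented by a $J$-map $\Sigma\to Y'$.
\end{claim}

For each $L\le J$, the set $(Y')^L$ is nonempty and path connected. Choose base points $x\in\Sigma^J$ and $y\in(Y')^J$. As a based $J$-space, $\Sigma$ is a suspension with trivial action on the suspension coordinate. So the classes represented by based $J$-maps form a subgroup. Since $J$ permutes a basis of $H_{n-1}(Y')$, it suffices to represent the orbit sum $\sum_{g\in J/L}g[\Sigma']$, where $\Sigma'$ is one of the spheres and $L$ is its stabilizer in $J$.

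Pick $z\in\Sigma\setminus\{x\}$ with stabilizer $L$. Let $\Delta$ be a round disk about $z$ whose translates under $J/L$ are disjoint and miss $x$, and let $\Delta'$ be a smaller concentric disk. Radial stretching gives an $L$-map of degree one from $\Delta'/\partial\Delta'$ onto $\Sigma$, and hence onto $\Sigma'$. Extend it over $\Delta$ by sending the radial segments of the remaining collar along a path in $(Y')^L$ that ends at $y$. Now extend equivariantly over $J\Delta$, and send the rest of $\Sigma$ to $y$. This proves the claim.

\begin{step}
A contractible polyhedron.
\end{step}

Triangulate $Y$ equivariantly, with the points $(e,j)$ among the vertices. Consider one pair $(s,j)$ from each $G$-orbit in $S\times\N$, say with $s\in S_e$. By the claim, there is a $G_s$-map $\Sigma\to Y$ representing $\partial(st^j)$. If $j\ge1$, then by (2) and (3) we may take its image in $Y_e[j-1,j+1]$. By equivariant simplicial approximation we may take it to be simplicial. Attach its simplicial mapping cone to $Y$, and attach translates of this cone for the other pairs in the orbit. The result is a finite-dimensional, locally finite simplicial $G$-complex $X$.

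There is no fixed point in $X$, since the stabilizer of a point outside $\Sigma$ lies in some $G_e$. By van Kampen's Theorem $X$ is simply connected, and by (1) it is acyclic. So it is contractible.

The ends of $X$ form the $G$-set $E$. For $j\ge1$, the union of $Y_e[j,\infty)$ and the cones indexed by $(s,i)$, with $s\in S_e$ and $i>j$, is a simply connected subcomplex. These subcomplexes are arbitrarily small neighborhoods of the end $e$.

Finally, $Y$ has the proper homotopy type of a tree with $(n-1)$-spheres attached. So in degrees at least $2$, its only cohomology with compact supports is $H_c^{n-1}(Y)$, the group of finitely supported functions on the set of spheres. The group $H_c^*(X,Y)$ is concentrated in degree $n$, and the coboundary $H_c^{n-1}(Y)\to H_c^n(X,Y)$ is the transpose of $\partial$. By (4), $H_c^i(X)=0$ for all $i\ge2$.

\begin{step}
The ball.
\end{step}

By the Completion Lemma~\ref{completion}, $X$ is an equivariant proper deformation retract of a PL $G$-manifold $N$ whose end compactification $\hat N=N\cup E$ is a ball with $E\subseteq\partial\hat N$. Homeomorphisms extend to the end compactification, so $G$ acts on $\hat N$. It has no fixed point in $E$. It has none in $N$ either, because $N$ retracts equivariantly to $X$.
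\end{proof}

\subsection{Recognizing the ball}

It remains to prove the lemma. The group plays no part after its first paragraph.

\begin{lemma}[Completion]\label{completion}
Let a finite group $G$ act simplicially on a contractible, finite-dimensional, locally finite, noncompact complex $X$ with finitely many ends. Assume that each end has arbitrarily small neighborhoods that are simply connected subcomplexes, and that $H^i_c(X)=0$ for $i\ge2$. Then $X$ is an equivariant proper deformation retract of a PL $G$-manifold $N$ whose end compactification $\hat N$ is a ball with the ends in its boundary.
\end{lemma}

\begin{proof}
Let $d=\dim X\ge1$, and take a proper PL embedding $\iota:X\to\R^a$ with $a\ge2d+5$. Then $x\mapsto(\iota(g^{-1}x))_{g\in G}$ is an equivariant proper PL embedding into a permutation representation $\R^m$. Choose an invariant triangulation of $\R^m$ in which $X$ is a subcomplex, and let $N$ be the second derived neighborhood of $X$. It is an invariant PL manifold that properly and equivariantly deformation retracts to $X$.

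We show that $\hat N$ is a manifold near a given end. Let $U$ be a simply connected subcomplex that is a neighborhood of this end and has no other end. Its frontier is compact and $X$ is acyclic, so $H_*(U)$ is finitely generated by the Mayer--Vietoris sequence. Hence there is a homotopy equivalence to $U$ from a finite complex of dimension at most $d+1$ \cite[Proposition 4C.1]{Hatcher}. Let $X'$ be its simplicial mapping cone. Then $X'$ is contractible and agrees with $U$ outside a compact set.

Consider the exact sequence
$$
\dots\to H^i_c\to H^i\to H^i_\infty\to H^{i+1}_c\to\cdots,
$$
where $H^*_\infty$ is the direct limit of the cohomology of the complements of compact sets. Applied to $X$, it shows that $H^i_\infty$ vanishes for $i\ge1$ at every end. Applied to $X'$, which has one end, it then shows that $H_c^*(X')=0$.

Since $\dim X'\le d+2$, general position extends the embedding of $U$ to a proper PL embedding of $X'$ in $\R^m$. Take a regular neighborhood $N'$ of $X'$ which, outside a compact set, coincides with the part of $N$ around the given end. It is contractible, and it is the mapping cylinder of a proper map $\pi:\partial N'\to X'$. By duality,
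$$
H_i(N',\partial N')\cong H_c^{m-i}(N')\cong H_c^{m-i}(X')=0,
$$
so $\partial N'$ is acyclic.

Let $O$ be a simply connected open subset of $X'$, and let $N'_O$ be the part of the mapping cylinder over $O$. Removing $O$ from the simply connected manifold $N'_O$ leaves it simply connected, since the codimension is at least $3$. What remains deformation retracts to $\pi^{-1}(O)$, which is therefore simply connected. Taking $O=X'$, we see that $\partial N'$ is contractible. Taking for $O$ open regular neighborhoods of the given subcomplexes, we see that $\partial N'$ is simply connected at infinity.

The interior of $N'$ is also simply connected at infinity. Indeed, it has arbitrarily small neighborhoods of infinity that are unions of the interior of some $N'_O$ and a collar $\partial N'\times(0,\varepsilon)$. Both pieces are simply connected, and their intersection is connected.

By \ref{T1} and \ref{T2}, $N'$ is a closed half-space. Thus $\hat N$ is a compact topological manifold, and the ends lie in its boundary. Deleting finitely many boundary points does not change its homotopy type, so $\hat N$ is contractible. The codimension argument above shows that $\partial N$ is simply connected, and hence so is $\partial\hat N$. Now apply \ref{T3}.
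\end{proof}

\begin{remark}
The attaching maps realize $\partial$ on the homology of $Y$, but we have no control over what they do on the fixed sets of subgroups. Near $E$, the fixed set of a $p$-subgroup is locally acyclic mod $p$ by Lemma~\ref{smith}, but nothing forces it to be an \ANR. This is how the action escapes Oliver's congruence.
\end{remark}

\section{From groups to lattices}\label{lattices}

\begin{theorem}\label{relation}
If the finite group $G$ is not in $\B$, there are properly induced $G$-lattices $A$ and $B$ with $\Z\oplus A\cong B$.
\end{theorem}

We first work at one prime. For a finite group $K$, let $R(K)$ and $R_p(K)$ be the Grothendieck rings, with respect to direct sum, of invertible $K$-lattices over $\Z$ and over $\Zp$. Let $I_p(G)\subseteq R_p(G)$ be the subgroup generated by the properly induced lattices.

\begin{lemma}\label{local}
If $G/O_p(G)$ is not $\F_p$-elementary, then $1\in I_p(G)$.
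\end{lemma}

\begin{proof}
Inflation carries properly induced lattices to properly induced lattices, so we may assume that $O_p(G)=1$. We show that every indecomposable invertible $M$ has its class in $I_p(G)$, by induction on the order of its vertex $L$.

If $L=1$, then $M$ is projective, and it suffices to see that $G$ is not itself one of the groups $C\rtimes T$ in \ref{A3}. If it were, the $p$-part of $C$ would be normal and hence trivial, and $G$ would be $\F_p$-elementary.

If $L\ne1$, then $N_G(L)\ne G$. The lattices $M'$ and $M''$ of \ref{A5} are invertible, and $[M]=[\Ind M']-[M'']\in I_p(G)$ by induction.
\end{proof}

\begin{lemma}\label{glue}
If $x\in R_p(K)$ has character zero, there is an element of $R(K)$ whose completion is $x$ at $p$ and is $0$ at every other prime.
\end{lemma}

\begin{proof}
After adding a complement, write $x=[M_p]-[\Zp[S]]$ for a finite $K$-set $S$. The two lattices have the same character, so $M_p$ embeds in $\Zp[S]$ with finite index. Put $M=M_p\cap\Z[S]$. Its completion is $M_p$ at $p$, and is $\Zl[S]$ at each prime $\ell\ne p$. So $[M]-[\Z[S]]$ is the required element, provided that $M$ is invertible.

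Choose a permutation lattice $F$ and a map $\rho:F\to M$ such that $F^L\to M^L$ is onto for every $L\le K$. This property survives completion at any prime $\ell$. It says that every map from a permutation lattice to $M\otimes\Zl$ lifts to $F\otimes\Zl$. As $M\otimes\Zl$ is invertible, its identity map lifts. So the class of $\rho$ in the finite group $\Ext^1_{\Z K}(M,\ker\rho)$ vanishes at every prime, and $\rho$ splits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{relation}]
All hyperelementary subgroups of $G$ are proper. By \ref{A1}, there is an integral combination $b\in R(G)$ of lattices $\Z[G/K]$, $K\ne G$, such that $z=1-b$ has character zero. Let $z_p$ be the completion of $z$ at $p$. It is zero if $p$ does not divide $|G|$.

If $p$ divides $|G|$, use Lemma~\ref{local} to write $1=\sum_{K\ne G}\Ind_K^Gy_K$ in $R_p(G)$. By Frobenius reciprocity,
$$
z_p=\sum_{K\ne G}\Ind_K^G\bigl(y_K\cdot\Res_K^Gz_p\bigr).
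$$
Each $y_K\cdot\Res^G_Kz_p$ has character zero. Lift it to $R(K)$ by Lemma~\ref{glue}, induce to $G$, and sum over $K$ and $p$. We get an element $z'\in R(G)$ with the same completions as $z$. Moreover $b+z'=[B_0]-[A_0]$, where $A_0$ and $B_0$ are properly induced.

All completions of $b+z'$ equal $1$. By the Krull--Schmidt Theorem, $\Z\oplus A_0$ and $B_0$ are in the same genus. By \ref{A4},
$$
\Z\oplus A_0\oplus\Z G\cong B_0\oplus W
$$
with $W$ projective. Free modules are properly induced and projective modules are invertible, so \ref{A2} gives properly induced $A_1$ and $B_1$ with $W\oplus A_1\cong B_1$. Take $A=A_0\oplus\Z G\oplus A_1$ and $B=B_0\oplus B_1$.
\end{proof}

\section{A fixed point theorem for locally acyclic compacta}\label{fixed}

\subsection{Fixed points and induced modules}

\begin{theorem}\label{fpt}
Let $G\in\B$, and let $X$ be a $k$-homology \AR\ for every prime field $k$. Then every action of $G$ on $X$ has a fixed point.
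\end{theorem}

We deduce this from the following proposition, which is proved in the next subsection.

\begin{proposition}\label{induction}
If a finite group $\Gamma$ acts without fixed points on a $k$-homology \AR, then $K_0(k\Gamma)$ is generated by modules induced from projective modules of proper subgroups.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{fpt}]
If $G$ is hyperelementary, put $k=\mathbb Q$, $\Gamma=G$ and $Y=X$. Otherwise choose $p$ such that $\Gamma=G/O_p(G)$ is $\F_p$-elementary, and put $k=\F_p$ and $Y=X^{O_p(G)}$. By Lemma~\ref{smith}, $Y$ is a $k$-homology \AR\ in both cases, and $Y^\Gamma=X^G$.

Write $\Gamma=C\rtimes T$ as in Definition~\ref{class}, with $T$ a $q$-group, and let $c$ generate $C$. If $k=\F_p$, ``character'' will mean Brauer character. By Proposition~\ref{induction}, it suffices to prove the next two claims, because $1/q$ is not an algebraic integer.

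\setcounter{claim}{0}
\begin{claim}
If $\chi$ is the character of a $kK$-module, where $K$ is a proper subgroup of $\Gamma$, then $(\Ind_K^\Gamma\chi)(c)$ is $q$ times an algebraic integer.
\end{claim}

Every conjugate of $c$ generates $C$. So the value is $0$ unless $C\le K$, and in that case it is $\sum_{g\in\Gamma/K}\chi(g^{-1}cg)$. A rational character is constant on the generators of $C$. The character of a module over $\F_p$ satisfies $\chi(c^{p^i})=\chi(c)$ for all $i$. In both cases the sum is therefore $[\Gamma:K]\chi(c)$, and $q$ divides $[\Gamma:K]$.

\begin{claim}
Some finitely generated projective $k\Gamma$-module has character $\pm1$ at $c$.
\end{claim}

The trivial module will do unless $k=\F_p$ and $q=p$. In that case $T$ acts faithfully on $C$, since $O_p(\Gamma)=1$. Let $r$ be the product of the primes dividing $|C|$. The kernel of $(\Z/|C|)^\times\to(\Z/r)^\times$ has order prime to $p$, so $T$ embeds in $(\Z/r)^\times$.

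Let $M=\F_p[x]/(\Phi_r)$, where $\Phi_r$ is the cyclotomic polynomial. Let $c$ act as multiplication by $x$, and let $u\in T\subseteq(\Z/r)^\times$ act by $x\mapsto x^u$. Over the algebraic closure of $\F_p$, this is the module of functions on the primitive $r$-th roots of unity, which $T$ permutes freely. So $M$ is free over the Sylow $p$-subgroup $T$, and hence is projective. Its character at $c$ is the sum of the complex primitive $r$-th roots of unity. This is $\pm1$, as $r$ is squarefree.
\end{proof}

\subsection{Applying controlled K-theory}

Let $\Omega$ be a finite $\Gamma$-CW complex with an invariant metric. Define an additive category $\OO$ as follows. An object is a $k\Gamma$-module with a $k$-basis that $\Gamma$ permutes freely, together with an equivariant function from the basis to $\Omega\times\N$. We require that only finitely many basis elements lie at each level $j\in\N$. A morphism is a $k\Gamma$-linear map whose nonzero matrix entries join basis elements whose levels differ by a bounded amount, and whose distance in $\Omega$ tends uniformly to $0$ as the level tends to $\infty$. Let $\OO^\natural$ be the idempotent completion of $\OO$. Placing modules at level $0$ defines a homomorphism $K_0(k\Gamma)\to K_0(\OO^\natural)$.

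The category $\OO$ is the obstruction category of Bartels, Farrell, Jones, and Reich \cite{BFJR}, in the case of a finite group. We use the following result, in the form given in \cite[Section 3]{BLR}: \emph{the sequence
$$
H_0^\Gamma(\Omega;\mathbf K_k)\longrightarrow K_0(k\Gamma)\longrightarrow K_0(\OO^\natural)
$$
is exact.} Here $H_*^\Gamma(-;\mathbf K_k)$ is the equivariant homology theory whose value on $\Gamma/K$ is the nonconnective K-theory $K_*(kK)$, and the first map is induced by $\Omega\to\Gamma/\Gamma$.

The negative K-groups of the Artinian rings $kK$ vanish \cite[Chapter XII]{Bass}. So the $0$-skeleton of $\Omega$ maps onto $H_0^\Gamma(\Omega;\mathbf K_k)$, and we obtain the following.

\begin{lemma}\label{kernel}
The kernel of $K_0(k\Gamma)\to K_0(\OO^\natural)$ is generated by modules induced from projective modules of the stabilizers of the vertices of $\Omega$. \qed
\end{lemma}

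\begin{proof}[Proof of Proposition~\ref{induction}]
Let $Y$ be the $k$-homology \AR, with an invariant metric, and choose an embedding $\iota:Y\to\R^a$. The equivariant map $y\mapsto(\iota(g^{-1}y))_{g\in\Gamma}$ misses the diagonal, since $Y^\Gamma=\emptyset$. Project to the orthogonal complement of the diagonal and normalize. This gives an equivariant map $f:Y\to\Omega$, where $\Omega$ is a linear sphere with $\Omega^\Gamma=\emptyset$.

Let $M$ be a finitely generated projective $k\Gamma$-module. By Lemma~\ref{kernel}, it suffices to show that $[M]=0$ in $K_0(\OO^\natural)$. All tensor products below are over $k$ and carry the diagonal action.

\setcounter{step}{0}
\begin{step}
Chains on $Y$ and on its nerves.
\end{step}

For a closed set $A\subseteq Y$, let $S(A)$ be the $k$-dual of the Alexander--Spanier cochain complex of $A$, tensored with $M$. Restriction of cochains is onto, so $S(A)$ is a subcomplex of $S(Y)$. It is augmented to $M$, and its homology is $H^*(A;k)^*\otimes M$. A point $y\in A$ and an element $m\in M$ define a $0$-chain $[y]\otimes m$.

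Write $B(y,\varepsilon)$ for a closed metric ball. Since $Y$ is compact, acyclic and locally acyclic, there is a function $\omega:(0,\infty)\to(0,\infty)$, with $\omega(\varepsilon)\to0$ as $\varepsilon\to0$, such that for all $y$ and $\varepsilon$,
\begin{equation}\label{fill}
\text{every reduced cycle in $S(B(y,\varepsilon))$ bounds in $S(B(y,\omega(\varepsilon)))$.}
\end{equation}

For $j\ge1$, take a finite closed cover of $Y$ of mesh less than $1/j$ and order at most $\dim Y+1$, and form the indexed cover consisting of all translates of its members. Let $N_j$ be the nerve of this cover, and let $N_0$ be the one-point nerve of $\{Y\}$. The $N_j$ are finite $\Gamma$-complexes whose dimensions have a common bound $d$. For a simplex $\sigma$, let $|\sigma|\subseteq Y$ be the intersection of the corresponding sets. Put
$$
C_j=C_*(N_j;k)\otimes M .
$$
These complexes are augmented to $M$, and $C_0=M$.

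Call a sequence of $k$-linear maps $\phi_j:C_j\to S(Y)$ \emph{small} if there are $\varepsilon_j\to0$ such that $\phi_j(\sigma\otimes M)\subseteq S(B(y,\varepsilon_j))$ whenever $y\in|\sigma|$. Then
\begin{enumerate}
\item there is a small sequence of chain maps $i_j:C_j\to S(Y)$ preserving the augmentation, and
\item any two such sequences are joined by a small sequence of chain homotopies.
\end{enumerate}
For (1), send $v\otimes m$ to $[y_v]\otimes m$ for each vertex $v$, where $y_v\in|v|$, and extend over the skeleta by \eqref{fill}. For (2), the difference of the two maps takes values in reduced cycles in degree $0$, and the same induction applies. In both cases \eqref{fill} is used at most $d+1$ times in succession, so the resulting sequence is small.

There are also maps in the other direction:
\begin{enumerate}[resume]
\item there are chain maps $r_j:S(Y)\to C_j$ preserving the augmentation such that, for each closed $A$, the chains in $r_j(S(A))$ involve only simplices all of whose vertices $v$ satisfy $|v|\cap A\ne\emptyset$.
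\end{enumerate}
Indeed, choose for each $y\in Y$ a vertex $\lambda(y)$ of $N_j$ with $y\in|\lambda(y)|$. The cover is finite and closed, so $\lambda$ sends a neighborhood of each point into a simplex. Thus $\lambda$ pulls simplicial cochains back to Alexander--Spanier cochains. Dualize and tensor with $M$.

\begin{step}
Making the maps equivariant.
\end{step}

Since $M$ is projective, it has a $k$-linear endomorphism $\theta$ with $\sum_{g\in\Gamma}g\theta g^{-1}=1$. Replace each of the above maps $\phi$ by
$$
\sum_{g\in\Gamma}g\circ\phi\circ(1\otimes\theta)\circ g^{-1}.
$$
This operation produces equivariant maps and leaves equivariant maps unchanged. It commutes with boundary operators and respects augmentations. It also preserves smallness and the condition in (3). So we may assume that $i_j$ and $r_j$ are equivariant, and that the homotopies in (2) are equivariant whenever the two given sequences are.

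\begin{step}
The shift.
\end{step}

Put $u_{lj}=r_li_j:C_j\to C_l$. For $l=j-1$, $j$ or $j+1$, the sequence $i_lr_li_j$ is small, by (1) and (3). By (2), it is joined to the sequence $i_j$ by small equivariant homotopies. Composing with $r_h$, we get homotopies
\begin{equation}\label{compose}
u_{hl}u_{lj}\simeq u_{hj}\qquad(|h-l|\le1,\ |l-j|\le1).
\end{equation}
All of these maps and homotopies send $\sigma\otimes M$ into the sum of those $\tau\otimes M$ for which $|\tau|$ lies within $\delta_j$ of $|\sigma|$, where $\delta_j\to0$.

We regard $C=\bigoplus_{j\ge0}C_j$ as a bounded complex in $\OO^\natural$, as follows. Orient each simplex $\sigma$ of $N_j$ and pick $y_\sigma\in|\sigma|$. The elements $g(\sigma\otimes1)$ form a freely permuted basis of $C_*(N_j;k)\otimes k\Gamma$, and we place $g(\sigma\otimes1)$ at $(f(gy_\sigma),j)$. Expressing $M$ as a summand of a free module exhibits $C$ as a summand of finitely many copies of the resulting complex. Since $f$ is uniformly continuous, the idempotent defining this summand and the boundary operators are morphisms of $\OO$. So are the sums over $j$ of the maps and homotopies in \eqref{compose}.

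Let $C'=\bigoplus_{j\ge1}C_j$, and set
$$
e=\bigoplus_{j\ge0}u_{jj},\qquad e'=\bigoplus_{j\ge1}u_{jj},\qquad
\alpha=\bigoplus_{j\ge0}u_{j+1,j},\qquad \beta=\bigoplus_{j\ge0}u_{j,j+1}.
$$
By \eqref{compose}, $e$ and $e'$ are idempotents of $C$ and $C'$ in the homotopy category of bounded complexes in $\OO^\natural$. Idempotents split in this category \cite[Theorem 2.8]{BS}. Let $D$ and $D'$ be the images of $e$ and $e'$. Again by \eqref{compose}, the maps $\alpha:C\to C'$ and $\beta:C'\to C$ satisfy
$$
\beta\alpha\simeq e,\qquad\alpha\beta\simeq e',\qquad e'\alpha e\simeq\alpha,\qquad e\beta e'\simeq\beta .
$$
Hence $D\simeq D'$. On the other hand, $u_{00}$ is the identity of $C_0=M$, because it preserves the augmentation. Hence $D\simeq M\oplus D'$. Homotopy equivalent bounded complexes have the same Euler characteristic in $K_0(\OO^\natural)$, and so $[M]=0$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

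\section{Applications: commuting maps, examples, and compact Lie groups}\label{applications}

For nilpotent groups the continuous and the smooth classifications agree.

\begin{corollary}\label{nilpotent}
A finite nilpotent group has a fixed point in every action on a ball if and only if at most two of its Sylow subgroups are noncyclic. In particular, commuting homeomorphisms of a ball whose orders divide $p^aq^b$, for primes $p$ and $q$, have a common fixed point.
\end{corollary}

\begin{proof}
Suppose that the Sylow subgroups of $G$ are cyclic at all primes other than $p$ and $q$. Then $G/O_p(G)$ is the direct product of a cyclic group of order prime to $pq$ and a $q$-group, so it is $\F_p$-elementary. Conversely, a group in $\B$ has noncyclic Sylow subgroups for at most two primes. The last statement follows for finite families, and then for all families by compactness.
\end{proof}

In general they do not agree.

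\begin{corollary}\label{S4}
Let $n$ be prime to $6$. Then $G=S_4\times\Z_n$ acts on a ball without fixed points if and only if $2$ has even order modulo $n$. Such an action is not a uniform limit of actions that are conjugate to smooth or simplicial ones.
\end{corollary}

\begin{proof}
Quotients of hyperelementary groups are hyperelementary, and $S_4$ is not. So neither $G$ nor $G/O_p(G)$, for $p$ odd, is hyperelementary. The only hyperelementary decomposition of $G/O_2(G)=S_3\times\Z_n$ has $C=\Z_3\times\Z_n$ and $T=\Z_2$, with $T$ inverting the first factor and centralizing the second. Thus $G\in\B$ exactly when some $i$ satisfies $2^i\equiv-1\pmod3$ and $2^i\equiv1\pmod n$. This says that $2$ has odd order modulo $n$.

Since $G$ has a series \eqref{oliver}, its smooth and simplicial actions on balls have fixed points. By compactness, so do uniform limits of their conjugates.
\end{proof}

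The product of a ball and the Hilbert cube is a Hilbert cube. So we also obtain groups, such as $S_4\times\Z_5$, which satisfy \eqref{oliver} but lack the fixed-point property of \cite{MTT}.

\begin{corollary}
Every finite group outside $\B$ acts on the Hilbert cube without fixed points. \qed
\end{corollary}

\begin{theorem}\label{lie}
Let $G$ be a compact Lie group with identity component $G_0$. Every action of $G$ on a ball has a fixed point if and only if $G_0$ is abelian and $G/G_0\in\B$.
\end{theorem}

\begin{proof}
If $G_0$ is nonabelian, then $G$ acts smoothly on a ball without fixed points, by Oliver \cite{Oliver76}. If $G/G_0\notin\B$, apply Theorem~\ref{main}.

Now let $G_0$ be a torus, let $G/G_0\in\B$, and let $G$ act on a ball $X$. We use the Smith theory of torus actions \cite[Chapters IV--VI]{Borel}. The action of $G_0$ on the double of $X$ has finitely many stabilizers, and its fixed set $F$ is a cohomology manifold over $\Z$. In particular $F$ is locally acyclic over every prime field. So is $X^{G_0}$, being a retract of $F$. Also, the fixed set of a torus acting with finitely many stabilizers on an acyclic finite-dimensional compactum is nonempty and acyclic. Hence $X^{G_0}$ is a $k$-homology \AR\ for every prime field $k$, and Theorem~\ref{fpt} applies to the action of $G/G_0$ on it.
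\end{proof}

Our construction makes no attempt to keep the dimension small.

\begin{question}
What is the least dimension of a ball on which $S_4\times\Z_5$ acts without fixed points?
\end{question}

\section{Tool declaration}

This paper was written by an artificial intelligence system. None of its proofs depends on machine computation.

\end{document}
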